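\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathcal H}
\newcommand{\ft}{\mathfrak t}

\title{Positivity for Laurent phenomenon algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wilson proved positivity for quasi-cluster algebras as a case of a general conjecture: a Laurent phenomenon algebra with positive exchange polynomials has positive Laurent expansions. We show that this conjecture is false, even when the exchange polynomials of every seed are positive. We then prove it in two settings. The first is finite type. The second is that of a seed with exchange polynomials $A_i+G_i$, where the $A_i$ are independent frozen variables and the $G_i$ are arbitrary positive polynomials. In both settings we obtain a basis which contains the cluster monomials and has non-negative structure constants.
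\end{abstract}

\tableofcontents

\section{Introduction}

A \textit{Laurent phenomenon (LP) algebra} is generated by \textit{cluster variables}. These are produced from an initial cluster $\{x_1,\ldots,x_n\}$ by repeated exchanges
$$x_ix_i'=\hat F_i .$$
In the cluster algebras of Fomin and Zelevinsky \cite{FZ} the right hand side is a binomial. Lam and Pylyavskyy \cite{LP1} allow it to be any irreducible polynomial divided by a suitable monomial, and they prove that every cluster variable is still a Laurent polynomial in every cluster. We call a Laurent polynomial \textit{positive} if its coefficients are non-negative integers. We call an LP algebra \textit{positive} if all of these Laurent expansions are positive.

Positivity for cluster algebras is due to Lee and Schiffler \cite{LS} and to Gross, Hacking, Keel and Kontsevich \cite{GHKK}. Burcroff, Lee and Mou \cite{BLM} extended it to generalised cluster algebras. For LP algebras, Lam and Pylyavskyy \cite[Section 1]{LP1} predicted positivity ``for a suitable initial seed''. Wilson \cite{W} proved it for the quasi-cluster algebras of non-orientable surfaces. He also recorded the belief that the only obstruction in general is a negative coefficient in an exchange polynomial. The most cautious form of this belief is the following.

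\medskip
\noindent\textbf{Conjecture.} \textit{If all exchange polynomials of all seeds of an LP algebra are positive, then the algebra is positive.}
\medskip

Another known case is that of the \textit{graph LP algebras} \cite{LP2}, whose initial exchange polynomials are linear, of the form $A_i+\sum_{i\to j}x_j$. Glew \cite{G} recently proved that they are positive. Glew and Pylyavskyy \cite{GP} proved that their cluster monomials multiply positively, and they report a stronger atomicity theorem of Tang for the same algebras.

We disprove the conjecture, and we prove positivity for two large classes.

\medskip
\noindent\textbf{Main Theorem.}
{\itshape
\begin{itemize}
\item[\textup{(A)}] The conjecture is false. There are counterexamples of rank $2$ over $\Z[a]$ and of rank $3$ over $\Z$.

\item[\textup{(B)}] Consider an LP algebra of finite type whose exchange polynomials are all positive, none being a single frozen variable. Then the algebra is positive. Once the frozen variables are inverted, the cluster monomials form a basis, and their non-negative combinations are exactly the elements which are positive in every cluster.

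\item[\textup{(C)}] Let $G_1,\ldots,G_n$ be any positive polynomials in $x_1,\ldots,x_n$ and frozen variables $\mathbf y$, with $G_i$ not involving $x_i$. Let $A_1,\ldots,A_n$ be further frozen variables. Then the LP algebra with initial exchange polynomials
$$F_i=A_i+G_i$$
is positive, and so are the exchange polynomials of all its seeds. Once the frozen variables are inverted, it has a $\Z$-basis which contains all cluster monomials and has non-negative structure constants.
\end{itemize}}

Part (C) puts no restriction on the rank or on the degrees and coefficients of the $G_i$, and it assumes nothing like skew-symmetry. Its linear case contains the positivity theorems of \cite{G} and \cite{GP}, since there the cluster monomials span the algebra \cite{DTW}. Part (B) gives back Wilson's theorem for unpunctured surfaces (Remark \ref{surfaces}). Part (C) becomes false if the $A_i$ are attached to non-constant monomials (Remark \ref{sharp}). Since (C) needs a seed with constant terms, it does not cover all cluster algebras or all punctured surfaces. We do not decide whether positivity holds for seeds without constant terms when \textit{every} coefficient is an indeterminate.

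The paper is organised as follows. Section 2 recalls LP algebras, together with a lemma on Newton polytopes which is essentially due to Cao \cite{C}. Sections 3 and 4 prove (A) and (B). The remaining sections prove (C).

In Section 5 we define \textit{theta functions} by counting finite sets of points in a non-archimedean disc. They are positive by construction. The idea of obtaining positivity from such counts of rational curves is that of Keel and Yu \cite{KY}, and the comparison with trees is a form of the tropical correspondence \cite{NS}. In Section 6 we prove a wall-crossing formula for these functions, using the nilpotent perturbation of \cite{GPS}; see also \cite{AG}. In Section 7 we obtain positive structure constants as in \cite{GHKK}. We then identify the cluster monomials with theta functions, by a version of the valuative independence theorem of Cheung, Magee, Mandel and Muller \cite{CMMM}. Our exchange polynomials need not be polynomials in a single monomial, so we prove each of these steps directly.

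Theta functions for LP algebras are also studied in a recent preprint of Fei \cite{F}. We use none of its results and have not compared its hypotheses with ours.

\section{Laurent phenomenon algebras}

\subsection{Seeds and mutation}

We follow \cite{LP1}. The coefficient ring $R$ is a polynomial ring over $\Z$ in finitely many \textit{frozen variables}, possibly none.

\begin{defn}
A \textbf{\textit{seed}} consists of a \textbf{\textit{cluster}} $x_1,\ldots,x_n$, algebraically independent over $R$, and irreducible \textbf{\textit{exchange polynomials}} $F_1,\ldots,F_n\in R[\mathbf x]$. We require that $F_i$ does not involve $x_i$ and is divisible by no $x_j$. Put
$$\hat F_j=F_j\Big/\prod_{i\ne j}x_i^{e_{ij}},$$
where $F_i^{e_{ij}}$ is the largest power of $F_i$ dividing the Laurent polynomial $F_j|_{x_i\leftarrow F_i/X}$, and $X$ is a new variable.
\end{defn}

\begin{defn}
\textbf{\textit{Mutation}} at $i$ replaces $x_i$ by $x_i'=\hat F_i/x_i$. The exchange polynomials which do not involve $x_i$ are kept. In every other $F_j$ we substitute $x_i\leftarrow(\hat F_i|_{x_j=0})/x_i'$ and remove all irreducible factors shared with $\hat F_i|_{x_j=0}$. We then multiply by a Laurent monomial to obtain a polynomial divisible by no variable of the new cluster. The \textbf{\textit{LP algebra}} $\A$ is generated over $R$ by all clusters obtained in this way. It has \textbf{\textit{finite type}} if there are finitely many seeds up to sign.
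\end{defn}

Mutation is only defined up to signs, and different choices change only the signs of cluster variables and exchange polynomials \cite[Section 3]{LP1}. All positivity statements refer to a suitable choice of signs.

\begin{thm}[Laurent phenomenon, \cite{LP1}]\label{laurent}
Every cluster variable is a Laurent polynomial over $R$ in every cluster.
\end{thm}

We write $\A^\pm$ for $\A$ with the frozen variables inverted. Expansions in a cluster are always regarded as Laurent polynomials over $\Z$ in both the cluster and the frozen variables. Let $\U\supseteq\A^\pm$ be the ring of functions having such an expansion in every cluster. A \textbf{\textit{cluster monomial}} is a monomial in one cluster times a Laurent monomial in the frozen variables.

\subsection{Newton polytopes}

All valuations in this paper are real and trivial on $\Q$. A \textit{monomial valuation} on a rational function field is given by weights on the variables, and sends a polynomial to the least weight of its terms. All hyperplanes pass through the origin. A real vector is \textbf{\textit{generic}} if it lies on no rational hyperplane.

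For subtraction-free mutations and expansions, the next lemma is due to Cao \cite{C}.

\begin{lem}\label{newton}
The set of monomial valuations with generic weights is the same for all clusters. Hence, for non-zero $h,h'\in\U$, an inclusion of Newton polytopes $\mathrm{Newt}(h)\subseteq\mathrm{Newt}(h')$ in one cluster implies the same inclusion in every cluster.
\end{lem}

\begin{proof}
A valuation $v$ is of this kind exactly when its values on the cluster and frozen variables are linearly independent over $\Q$. Mutation preserves this, because $v(x_i')=v(\hat F_i)-v(x_i)$ and $v(\hat F_i)$ is an integer combination of the other values. Generic weights are dense, so the inclusion holds if and only if $v(h)\ge v(h')$ for all such $v$.
\end{proof}

\section{A counterexample to the positivity conjecture}

Consider the three distinct primes
$$\sigma=1-a+a^2,\qquad p=1+a,\qquad q=1+a+a^2$$
of $\Z[a]$. Although $\sigma$ is not positive, both $\sigma p=1+a^3$ and $\sigma q=1+a^2+a^4$ are.

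\begin{thm}\label{counter}
The LP algebra over $\Z[a]$ with initial seed
$$\{(x_0,\ 1+a^3+x_1^2),\ (x_1,\ 1+a^2+a^4+x_0^2)\}$$
has only positive exchange polynomials, but it is not positive. The same is true of the rank $3$ LP algebra over $\Z$ obtained by making $a$ a cluster variable with exchange polynomial $2$.
\end{thm}

\begin{proof}
\textbf{Case 1}: rank $2$. Define polynomials $P_k(X)$ for $k\in\Z$ by
$$\begin{array}{lll}
P_1=\sigma p+X^2,& P_2=\sigma p^2+qX^2,& P_k=\sigma p^kq^{k-3}+X^2,\\[1mm]
P_0=\sigma q+X^2,& P_{-1}=\sigma q^2+pX^2,& P_{1-k}=\sigma q^kp^{k-3}+X^2,
\end{array}$$
where $k\ge3$. They are all positive. They are irreducible, being primitive quadratics with no real root when $a>0$. We have
$$X^2P_{k-1}\big(P_k(0)/X\big)=\gamma_kP_{k+1}(X)\qquad(k\ge1),$$
where $\gamma_1=\sigma$, $\gamma_2=\sigma p$, $\gamma_3=\sigma p^2$ and $\gamma_k=\sigma p^{k-1}q^{k-4}$ for $k\ge4$. Each $\gamma_k$ divides $P_k(0)$, so it is exactly the factor removed by mutation. Mutation in the other direction is the same with $p$ and $q$ interchanged. Also $\hat F=F$ throughout, since each exchange polynomial involves the other cluster variable.

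The clusters are therefore the pairs $\{x_k,x_{k+1}\}$, with $x_{k-1}x_{k+1}=P_k(x_k)$, and the $P_k$ are all the exchange polynomials. Now
\begin{align*}
x_{-1}=\frac{x_0^2+\sigma q}{x_1}
&=\frac{x_1^4+2\sigma p\,x_1^2+\sigma(\sigma p^2+qx_2^2)}{x_1x_2^2}\\
&=\frac{P_2(x_2)^3}{x_2^2x_3^3}+\frac{2\sigma p\,P_2(x_2)}{x_2^2x_3}+(1-a+a^2)\frac{x_3}{x_2^2}.
\end{align*}
So $ax_3x_2^{-2}$ has coefficient $-1$, while $x_3x_2^{-2}$ has coefficient $1$.

\textbf{Case 2}: rank $3$. Since $P_k|_{a=0}=1+X^2$, the Laurent polynomial $P_k|_{a\leftarrow2/b}$ is not divisible by $2$. So in the seeds containing $a$ we again have $\hat F=F$, and the $x_k$ mutate as before.

Mutation at $a$ produces $b=2/a$ and the positive exchange polynomials $b^eP_k|_{a\leftarrow 2/b}$, where $e=\deg_aP_k$. Substituting $b\leftarrow2/a$ in such a polynomial gives $2^ea^{-e}P_k$. Hence its $\hat F$ is $P_k|_{a\leftarrow2/b}$, which is the same function as before. Up to units, $\sigma,p,q$ become the distinct primes $b^2-2b+4$, $b+2$, $b^2+2b+4$ of $\Z[b^{\pm1}]$. So the computation of Case 1 also describes the mutations of the $x_k$ in these seeds.

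Thus the clusters are $\{a,x_k,x_{k+1}\}$ and $\{b,x_k,x_{k+1}\}$, all exchange polynomials are positive, and the expansion of $x_{-1}$ is unchanged. No change of signs makes it positive. Indeed, the last term forces $a\mapsto-a$, and then the first term has coefficients of both signs.
\end{proof}

This proves part (A) of the Main Theorem.

\begin{rmk}\label{sharp}
Start instead from $P_0=\sigma q+A_0X^2$ and $P_1=\sigma p+A_1X^2$, with new frozen variables $A_0,A_1$. Then $P_2=A_0\sigma p^2+qX^2$, and $x_{-1}$ still contains the term $\sigma x_3/x_2^2$. So in part (C) it matters that the new coefficients are constant terms.
\end{rmk}

\section{Positivity for LP algebras of finite type}

\begin{proof}[Proof of part (B) of the Main Theorem]
Define the \textit{size} of a Laurent monomial in any cluster to be its value when the initial cluster variables and the frozen variables are set to $1$. Sizes are positive, because the exchange polynomials are.

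Let $h\in\U$, and write $h=\sum h_jx_i^j=\sum h_j'x_i'^j$ in two adjacent clusters. Then
\begin{equation}\label{back}
h_{-e}=\hat F_i^{\,e}\,h_e'\qquad(e>0).
\end{equation}
So the coefficient of a monomial $Mx_i^{-e}$ is a positive combination of the coefficients of the monomials $(M/M_1)x_i'^e$, where $M_1$ runs over the monomials of $\hat F_i^e$. Each of these is \textit{strictly larger} in size than $Mx_i^{-e}$. Indeed, their ratio is $\hat F_i^e/M_1$, and $\hat F_i$ is positive and is not a monomial with coefficient $1$. By finite type, only finitely many sizes occur in all the expansions of $h$ together.

\textbf{Step 1}: the cluster monomials span $\U$. Fix a valuation $v$ as in Lemma \ref{newton}, and let $h\neq0$. In each cluster there is a unique Laurent monomial of valuation $v(h)$, and it occurs in $h$. Let $u$ be one of largest size among these.

Suppose $u=Mx_i^{-e}$ with $e>0$, and let $M_1$ be the monomial of $\hat F_i^e$ of least valuation. Then $(M/M_1)x_i'^e$ has the same valuation and larger size, a contradiction. So $u$ is a cluster monomial. If $c$ is its coefficient, then $v(h-cu)>v(h)$. By Lemma \ref{newton}, $\mathrm{Newt}(h-cu)\subseteq\mathrm{Newt}(h)$ in the initial cluster. This polytope has finitely many lattice points, so repeating the step eventually gives $0$.

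\textbf{Step 2}: reading off coordinates. Suppose a cluster monomial $u'$ of some cluster occurs in the expansion of a cluster monomial $u$ in that cluster. By Lemma \ref{newton}, $u'=\lambda u$ with $\lambda\in\Z$. Since $u$ has integer coefficients and sizes are positive, $\lambda=1$. (This is the argument of \cite{C}.) Hence the cluster monomials form a basis of $\U=\A^\pm$. The $u$-coordinate of $h$ is the coefficient of $u$ in any cluster in which $u$ is a cluster monomial. In particular, an element which is positive in every cluster has non-negative coordinates.

\textbf{Step 3}: the converse. Suppose some expansion of $h$ has a negative coefficient. Among all monomials with a negative coefficient, in all clusters, choose one of largest size. By (\ref{back}) it contains no cluster variable to a negative power. So it is a cluster monomial, and $h$ has a negative coordinate. It follows that every cluster monomial is positive in every cluster.
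\end{proof}

\begin{rmk}\label{surfaces}
Part (B) implies the Main Theorem of \cite{W} for unpunctured surfaces. There a cluster variable is a lambda length times a monomial in square roots of frozen variables, so it suffices to treat lambda lengths. By the monomial substitution of \cite[Section 7]{W}, we may start from a triangulation consisting of arcs.

Given a quasi-arc $\alpha$, glue together, in order, a copy of each triangle it crosses. This gives a triangulated polygon or M\"obius strip in which $\alpha$ has the same lambda length. If there is only one triangle, this length is a Laurent monomial. Otherwise the new surface, with its boundary segments frozen, defines an LP algebra of finite type with positive exchange polynomials \cite{DP,W0}, and part (B) applies.
\end{rmk}

\section{Configurations of points}

From now on we are in the setting of part (C). Put $t_i=A_i^{-1}$ and
$$f_i=1+t_iG_i=1+\sum_a\pi_{i,a}x^a,\qquad \log f_i=\sum_as_{i,a}x^a .$$
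Here $\pi_{i,a}\in t_i\N[\mathbf y]$ and $s_{i,a}\in t_i\Q[\mathbf y][[t_i]]$. Let $\ft$ be the ideal $(t_1,\ldots,t_n)$. We write $a(i)$ for the $i$th coordinate of a vector $a$. A \textbf{\textit{type}} is a pair $(i,a)$ with $a\in\N^n$ and $a(i)=0$, and $i$ is its \textbf{\textit{colour}}.

\subsection{Theta functions}

Let $Q\in\R^n$ be generic. Let $K$ be an algebraic closure of the rational function field $\Q(c_1,\ldots,c_n)$. Extend to $K$ the monomial valuation with $v(c_i)=-Q(i)$.

\begin{defn}\label{theta}
Let $g\in\Z^n$. A \textbf{\textit{$g$-configuration}} is a finite set $W\subset K^\times$ of points of positive valuation, each $z\in W$ carrying a type $(i_z,a_z)$, such that the functions
\begin{equation}\label{curve}
X_j(w)=w^{g(j)}\prod_{z\in W}(w-z)^{a_z(j)}
\end{equation}
satisfy $X_{i_z}(z)=c_{i_z}$ for all $z\in W$. The \textbf{\textit{theta function}} is the sum over all $g$-configurations, including the empty one,
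$$\vartheta_{g,Q}=x^g\sum_W\prod_{z\in W}\pi_{i_z,a_z}x^{a_z}.$$
\end{defn}

By Lemma \ref{transverse} below, there are finitely many configurations with any given types. So $\vartheta_{g,Q}$ lies in $\Z[\mathbf y][\mathbf x^{\pm1}][[\mathbf t]]$. It has non-negative coefficients and is congruent to $x^g$ modulo $\ft$.

\begin{exmp}
Let $f_1=1+t_1x_2$, $f_2=1+t_2x_1$ and $g=(-1,-1)$. The one-point configurations $\{1/c_1\}$ and $\{1/c_2\}$ contribute $x^gt_1x_2$ and $x^gt_2x_1$. Two points $z_1,z_2$ of colours $1,2$ would need $1-z_2/z_1=c_1$ and $1-z_1/z_2=c_2$, which is impossible. This agrees with the familiar expansion $(1+t_1x_2+t_2x_1)/(x_1x_2)$.
\end{exmp}

To count configurations, we label their points and allow them to coincide. Let $S$ be a finite set of \textit{labels} $l$, each with a type $(i_l,a_l)$, and put $a(S)=\sum_{l\in S}a_l$. Consider the following equations in non-zero unknowns $w_l$, where $0^0=1$:
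\begin{equation}\label{system}
\Psi_l(w):=w_l^{g(i_l)}\prod_{l'\in S}(w_l-w_{l'})^{a_{l'}(i_l)}=b_l\qquad(l\in S).
\end{equation}
In the \textbf{\textit{special system}} we take $b_l=c_{i_l}$. In the \textbf{\textit{general system}} the $b_l$ are independent indeterminates.

\subsection{The special system}

The next lemma is an explicit form of the fact that a rational curve through a general point is free.

\begin{lem}\label{transverse}
Consider a solution of the special system in a field containing $\Q(\mathbf c)$. Then $w_l=w_{l'}$ implies $i_l=i_{l'}$, and the Jacobian matrix of $(\Psi_l)$ is invertible at the solution. In particular there are finitely many solutions, and they are algebraic over $\Q(\mathbf c)$.
\end{lem}

\begin{proof}
Let $W$ be the set of values of the $w_l$. For $z\in W$, let $I(z)$ be the set of colours of the labels at $z$, and let $a_z$ be the sum of their vectors. Define $X_j$ by (\ref{curve}) and put $\rho_j=X_j'/X_j$. For $i\in I(z)$ we have $X_i(z)=c_i\ne0$, so $a_z(i)=0$.

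By a \textit{variation} we mean a column vector of rational functions
$$\eta(w)=\eta(\infty)+\sum_{z\in W}\frac{\delta_z\,a_z}{w-z},$$
together with the scalars $\delta_z$, such that $\eta_i(z)=\rho_i(z)\delta_z$ for all $z\in W$ and $i\in I(z)$.

Let $\Delta$ be the determinant of $n$ variations, and fix $z$. By constant column operations we may assume that $\delta_z=0$ in all columns but the first. Those columns are then regular at $z$, and vanish there in the rows $I(z)$. The first column has at most a simple pole, and has none in the rows $I(z)$. Hence
\begin{equation}\label{order}
\mathrm{ord}_z\Delta\ge|I(z)|-1\ge0 .
\end{equation}
So $\Delta$ has no poles, and equals its value at $\infty$.

Let $D$ be a derivation of the field, acting on the coefficients of rational functions of $w$. Differentiating $X_i(z)=c_i$ shows that $\big(-D\log(X_i/c_i)\big)_i$ is a variation with $\delta_z=Dz$. Its value at $\infty$ is $(Dc_i/c_i)_i$. Extensions of the derivations $c_j\,\partial/\partial c_j$ therefore give $n$ variations with $\Delta=1$. By (\ref{order}), each $I(z)$ is a single colour $i$.

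Suppose that $\rho_i(z)=0$. Then $X_i/c_i=1+(w-z)^2h(w)$ with $h$ regular at $z$. So row $i$ vanishes at $z$, and it vanishes to order two in any column with $Dz=0$. The same column operations now give $\Delta(z)=0$, a contradiction. Thus $\rho_i(z)\ne0$.

Finally, let $(\delta_l)$ lie in the kernel of the Jacobian. This says that $\eta=\sum_l\delta_la_l/(w-w_l)$ satisfies $\eta_{i_l}(w_l)=\rho_{i_l}(w_l)\delta_l$. So $\delta_l$ depends only on the point $w_l$, and $\eta$ is a variation vanishing at $\infty$. Replacing any one of our $n$ columns by $\eta$ gives determinant $0$. By Cramer's rule $\eta=0$, and so every $\delta_l=0$.
\end{proof}

\subsection{The general system and trees}

Let $Z$ be the set of solutions of the general system in $\overline{\Q(\mathbf b)}$. The coordinates of a solution are algebraically independent, and in particular distinct. The set $Z$ is empty unless the $\Psi_l$ are algebraically independent. In that case we identify $b_l$ with $\Psi_l$, and $Z$ is the finite set of $\Q(\mathbf b)$-embeddings of $\Q(\mathbf w)$.

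Given a valuation, the \textbf{\textit{depth}} of a solution is $\min_lv(w_l)$. For $q\in\R^S$, extend the monomial valuation with $v(b_l)=-q_l$ to $\overline{\Q(\mathbf b)}$, and put
$$N(g,S;q)=\#\{\text{solutions of positive depth}\},\qquad N(g,\emptyset;q)=1.$$
Adjoin variables $\lambda_l$ of weight $0$. The depths are then the valuations of the roots of
\begin{equation}\label{chi}
\chi(Y)=\prod_{w\in Z}\Big(Y-\sum_l\lambda_lw_l\Big)\in\Q(\mathbf b,\boldsymbol\lambda)[Y].
\end{equation}
The Newton polygon of $\chi$ shows that \textit{the multiset of depths is independent of the extension and varies continuously with $q$}.

Let $T$ be a rooted binary tree with leaf set $S\cup\{0\}$. It has $|S|$ internal vertices. Write $l\wedge l'$ for the last common ancestor of two leaves. Define a square integer matrix $M_T$, acting on real functions $d$ on the internal vertices, by
$$(M_Td)_l=g(i_l)\,d(l\wedge0)+\sum_{l'\ne l}a_{l'}(i_l)\,d(l\wedge l').$$
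We call $T$ \textbf{\textit{admissible}} at $q$ if $M_T$ is invertible and $d=-M_T^{-1}q$ increases strictly away from the root.

\begin{lem}\label{trees}
For generic $q$, the multiset of depths consists of $|\det M_T|$ copies of $d(\mathrm{root})$ for each admissible tree $T$.
\end{lem}

\begin{proof}
Take a solution and put $w_0=0$. The subsets of $S\cup\{0\}$ cut out by discs form a rooted tree $T$. It carries a strictly increasing function $d$ such that $v(w_l-w_{l'})=d(l\wedge l')$, and the depth is $d(\mathrm{root})$. By (\ref{system}), the $q_l$ are integer combinations of the values of $d$. As $q$ is generic, there are $|S|$ internal vertices and their values are linearly independent over $\Q$. So $T$ is binary and admissible.

For each internal vertex choose one difference $w_l-w_{l'}$ with $l\wedge l'$ equal to that vertex. These differences form a basis of the linear forms in $\mathbf w$. The valuation induced on $\Q(\mathbf w)$ is monomial in them with weights $d$, so it is determined by $T$.

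Conversely, let $T$ be admissible and consider this monomial valuation. Any other difference belonging to the same vertex equals, up to sign, the chosen one plus differences belonging to its descendants. So $v(w_l-w_{l'})=d(l\wedge l')$ for all pairs, and $v(\Psi_l)=-q_l$. In particular the $\Psi_l$ are algebraically independent.

Thus admissible trees correspond to the extensions of $v$ from $\Q(\mathbf b)$ to $\Q(\mathbf w)$. The extension given by $T$ has ramification index $|\det M_T|$ and residue degree $1$. In residue characteristic zero, the number of embeddings inducing an extension is the product of these two numbers.
\end{proof}

\subsection{Comparing the two systems}

\begin{lem}\label{lines}
Suppose a line in $\R^n$ has rational direction and contains a generic point. If it meets a rational hyperplane $H$, then it does so transversally, at a point on no other rational hyperplane. Every line through that point which is transverse to $H$ again contains a generic point.
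\end{lem}

\begin{proof}
If two independent rational forms vanished at a point of the line, some non-zero rational combination of them would vanish on the whole line. This gives the first claim. The new line is contained in none of the countably many rational hyperplanes, which gives the second.
\end{proof}

\begin{lem}\label{rigid}
Let $Q$ be generic. Suppose $w$ solves (\ref{system}) in a valued field, has distinct coordinates, and $v(b_l)=-Q(i_l)$ for all $l$. Then every $v(w_l)$ lies in the $\Q$-span $V$ of the coordinates of $Q$.
\end{lem}

\begin{proof}
For $z$ in the field and $r\in\R$, put
$$P(z,r)=Q+\min(v(z),r)\,g+\sum_l\min(v(z-w_l),r)\,a_l,$$
and let $a(z,r)$ be the sum of those $a_l$ with $v(z-w_l)>r$. Note that $P(z,r)=P(z',r)$ whenever $v(z-z')\ge r$.

We claim that for $r\ge v(w_l)$ the vectors $P(w_l,r)$ and $a(w_l,r)$ lie on a common rational hyperplane. We prove this for all $l$ at once by letting $r$ decrease. For large $r$, coordinate $i_l$ of both vectors is zero. While $a(w_l,r)$ stays constant, $P(w_l,r)$ moves parallel to it, so the claim persists.

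As $r$ drops below a value $r_1>v(w_l)$, the vector $a(w_l,r)$ becomes a sum of vectors $a(w_{l'},r_1)$. Each of these shares a rational hyperplane with the same point $P=P(w_l,r_1)$. If $P$ lies on only one rational hyperplane, that hyperplane contains the sum. Otherwise $P$ lies in a rational subspace of codimension two, and some rational hyperplane contains this subspace and the sum. This proves the claim.

Now follow $P(0,r)$ as $r$ increases. At first it equals $Q+r(g+a(S))$, so it moves along a line through a generic point. At each value $r=v(w_l)$ it lies on a rational hyperplane $H$, by the claim. Lemma \ref{lines} shows that $H$ is unique and is met transversally. The velocity changes there by minus a sum of vectors $a(w_{l'},r)$, and these all lie in $H$. So the new velocity is transverse to $H$, and the lemma applies to the next segment too.

Inductively, each $v(w_l)$ is the solution of an equation $\nu(Q'+rm)=0$, where $Q'\in V^n$, the form $\nu$ and the vector $m$ are rational, and $\nu(m)\ne0$. Hence it lies in $V$.
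\end{proof}

Define $\iota:\R^n\to\R^S$ by $\iota(p)_l=p(i_l)$.

\begin{prop}\label{special}
For generic $Q$, the special system has exactly $N(g,S;\iota Q)$ solutions of positive depth in $K$.
\end{prop}

\begin{proof}
Realise the general system by $b_l=c_{i_l}(1+\epsilon\gamma_l)$, with new indeterminates $\epsilon$ and $\gamma_l$. For $s\ge0$, let $v_s$ be the monomial valuation with weights $-Q(i)$ on $c_i$, weight $s$ on $\epsilon$, and weight $0$ on the $\gamma_l$ and $\lambda_l$. Then $v_s(b_l)=-Q(i_l)$ for all $s$, and $v_0$ restricts to the valuation defining $N(g,S;\iota Q)$.

By Newton polygons, the multiset of depths and the multisets $\{v_s(w_l)\}_{w\in Z}$ vary continuously with $s$. By Lemma \ref{rigid} they take values in a countable set. So they do not depend on $s$.

For a non-zero rational function $h=h_0\epsilon^e+O(\epsilon^{e+1})$ with $h_0\neq0$, we have $v_s(h)=es+v_s(h_0)$ for large $s$. Apply this to the coefficients of $\prod_{w\in Z}(Y-w_l)$. Their valuations are bounded below, and that of the constant term is constant. So they are regular at $\epsilon=0$, and the constant term does not vanish there. Thus every $w_l$ is a Puiseux series in $\epsilon$ of order zero.

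Setting $\epsilon=0$ therefore maps $Z$ to the solutions of the special system. This map is a bijection, by Lemma \ref{transverse} and Hensel's lemma. So $\chi|_{\epsilon=0}$ is the polynomial (\ref{chi}) of the special system. As $s\to\infty$, the valuations of the coefficients of $\chi$ tend to those of $\chi|_{\epsilon=0}$. Hence the two systems have the same depths.
\end{proof}

\begin{prop}\label{expansion}
For generic $Q$ we have
$$\vartheta_{g,Q}=\sum_{r\ge0}\frac1{r!}\sum_{S}N(g,S;\iota Q)\,x^{g+a(S)}\prod_{l\in S}s_{i_l,a_l},$$
where the inner sum is over all assignments of types to $S=\{1,\ldots,r\}$.
\end{prop}

\begin{proof}
By Proposition \ref{special}, the right hand side is a sum over solutions of special systems. Merge the labels which lie at the same point, and add their vectors. They have the same colour by Lemma \ref{transverse}, so the result is a $g$-configuration. Conversely, every way of splitting the points of a configuration into labels gives a solution. At a point of type $(i,a)$, the total weight of the splittings is the coefficient of $x^a$ in $\sum_{j\ge1}(\log f_i)^j/j!=f_i-1$. This is $\pi_{i,a}$.
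\end{proof}

\section{Wall-crossing}

\subsection{Wall-crossing for the general system}

Fix a finite set $E$ of labels, and regard $\iota$ as a map to $\R^E$. Work over the ring $\Q[\tau_l:l\in E]/(\tau_l^2)$, and put $\tau_S=\prod_{l\in S}\tau_l$. For $q\in\R^E$, define a linear map on Laurent polynomials over this ring by
$$\Theta^q(x^g)=\sum_{S\subseteq E}N(g,S;q|_S)\,\tau_S\,x^{g+a(S)}.$$
It is the identity modulo nilpotents, so it is invertible.

\begin{defn}
A \textbf{\textit{twig}} is a rooted binary tree $U$ with non-empty leaf set $S_U\subseteq E$. Let $B_U$ be the $|S_U|\times(|S_U|-1)$ matrix given by
$$(B_Ud)_l=\sum_{l'\in S_U\setminus\{l\}}a_{l'}(i_l)\,d(l\wedge l').$$
Define integral linear forms, up to a common sign, by
$$\omega_U(q)=\det\big(\,q|_{S_U}\ \big|\ B_U\big),\qquad\nu_U=\omega_U\circ\iota.$$
The \textbf{\textit{walls}} are the hyperplanes $\omega_U=0$ with $\nu_U\ne0$. They cut $\R^E$ into open \textbf{\textit{chambers}}.
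\end{defn}

The columns of $B_U$ add up to $\iota(a(S_U))|_{S_U}$. Hence $\nu_U(a(S_U))=0$.

Deleting the root of a tree $T$ on $S\cup\{0\}$ leaves a twig $U$ and a tree $T'$ on $S'\cup\{0\}$, where $S=S_U\sqcup S'$. Put $p=g+a(S')$ and $d_0=d(\mathrm{root})$. The equation $M_Td=-q$ becomes
\begin{align*}
d_0\,\iota(p)+B_Ud|_U&=-q\quad\text{on }S_U,\\
d_0\,\iota(a(S_U))+M_{T'}d|_{T'}&=-q\quad\text{on }S'.
\end{align*}
This system is block triangular. So, with $\det M_{T'}=1$ when $S'=\emptyset$,
\begin{equation}\label{block}
|\det M_T|=|\nu_U(p)|\,|\det M_{T'}|,\qquad \nu_U(p)\,d_0=-\omega_U(q).
\end{equation}

\begin{prop}\label{cross}\leavevmode
\begin{itemize}
\item[\textup{(a)}] $\Theta^q$ depends only on the chamber of $q$.
\item[\textup{(b)}] If $S\ne\emptyset$ and $\iota(g+a(S))$ lies in the closure of the chamber of $q$, then $N(g,S;q|_S)=0$.
\item[\textup{(c)}] Let $q_-,q_+$ lie in adjacent chambers, separated by a wall $\omega=0$. Scale $\omega$ so that $\omega(q_+)>0$ and $\nu=\omega\circ\iota$ is a primitive integral form. Then $\Theta^{q_-}(\Theta^{q_+})^{-1}$ is a ring automorphism $x^p\mapsto x^p\varphi^{\nu(p)}$, where $\varphi-1$ is nilpotent and its exponents lie in $\ker\nu$.
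\end{itemize}
\end{prop}

\begin{proof}
For generic $q$, every depth is one of the numbers $-\omega_U(q)/\nu_U(p)$, by Lemma \ref{trees} and (\ref{block}). By continuity the same holds for all $q$. So no depth vanishes inside a chamber, which gives (a). Since $\nu_U(p)=\omega_U(\iota(g+a(S)))$, all these numbers are negative in the situation of (b).

For (c), take $q_0$ in the common facet and on no other rational hyperplane. Fix $g$, and take $q_\pm$ generic and close to $q_0$. By continuity of the depths, only trees with $d_0(q_0)=0$ can contribute to $N(g,S;q_+)-N(g,S;q_-)$. For such a tree $\omega_U$ is proportional to $\omega$. Choose its sign so that $\omega_U=k_U\omega$ with $k_U>0$.

The form $d_0$ and the increments of $d$ along the internal edges are linearly independent rational forms in $q$. So no increment vanishes at $q_0$, and $T$ is admissible at $q_\pm$ if and only if it is admissible at $q_0$. As $d_0(q_0)=0$, this amounts to two independent conditions:
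\begin{itemize}
\item The solution of $B_Ud=-q_0|_{S_U}$ is positive and strictly increasing. We then call $U$ \textit{active}. This does not depend on $g$ or $S'$.
\item Either $S'=\emptyset$, or $T'$ is admissible at $q_0|_{S'}$ and has positive root value.
\end{itemize}
The form $\omega$ involves only coordinates in $S_U$, so $q_0|_{S'}$ is generic. The sum of $|\det M_{T'}|$ over the trees in the second condition is therefore $N(g,S';q_0)=N(g,S';q_+)$.

By (\ref{block}), the tree $T$ is counted at $q_-$ if $\nu(p)>0$, and at $q_+$ if $\nu(p)<0$. In both cases it contributes $k_U\nu(p)|\det M_{T'}|$ to $N(g,S;q_-)-N(g,S;q_+)$. Hence $\Theta^{q_-}$ is $\Theta^{q_+}$ followed by
$$x^p\mapsto x^p\big(1+\nu(p)(\varphi-1)\big),\qquad\varphi=1+\sum_{U\text{ active}}k_U\,\tau_{S_U}x^{a(S_U)}.$$
Every $S_U$ here contains the support of $\omega$. So $(\varphi-1)^2=0$, and the map is $x^p\mapsto x^p\varphi^{\nu(p)}$.
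\end{proof}

\subsection{Wall-crossing for theta functions}

\begin{thm}\label{walls}
There are finite sets $\HH_1\subseteq\HH_2\subseteq\cdots$ of rational hyperplanes in $\R^n$ such that the following hold modulo $\ft^{k+1}$.
\begin{itemize}
\item[\textup{(a)}] $\vartheta_{g,Q}$ depends only on the chamber $C$ of $\HH_k$ containing $Q$. We denote it by $\vartheta_{g,C}$.
\item[\textup{(b)}] If $m\in\overline C$, the coefficient of $x^m$ in $\vartheta_{g,C}$ is $1$ for $m=g$ and $0$ otherwise.
\item[\textup{(c)}] Let $C,C'$ be adjacent chambers. Let $\nu$ be the primitive integral form which vanishes on their common facet and is positive on $C'$. There is a positive $\varphi\equiv1\pmod\ft$, with exponents in $\ker\nu$, such that $x^p\mapsto x^p\varphi^{\nu(p)}$ sends $\vartheta_{g,C'}$ to $\vartheta_{g,C}$ for all $g$.
\end{itemize}
\end{thm}

\begin{proof}
Only finitely many types have $s_{i,a}\notin\ft^{k+1}$. Let $E$ consist of $k$ labels of each such type, and let $\HH_k$ consist of the kernels of the non-zero $\nu_U$.

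Let $\Sigma_{i,a}$ be the sum of the $\tau_l$ of type $(i,a)$. These sums generate a subring whose only relations are $\Sigma_{i,a}^{k+1}=0$. Moreover, $\Sigma_{i,a}^j/j!$ is the sum of $\tau_S$ over all sets of $j$ labels of that type. The number $N(g,S;\iota Q)$ depends only on the types in $S$, so $\Theta^{\iota Q}$ is defined over this subring. By Proposition \ref{expansion}, the specialisation $\Sigma_{i,a}\mapsto s_{i,a}$ sends $\Theta^{\iota Q}(x^g)$ to $\vartheta_{g,Q}$ modulo $\ft^{k+1}$. So (a) and (b) follow from Proposition \ref{cross}.

In (c), the walls separating $\iota C$ from $\iota C'$ are those with $\nu_U$ proportional to $\nu$. Their automorphisms compose by multiplying the functions $\varphi$. The composite is defined over the subring, because both maps $\Theta$ are. Evaluating it at some $x^p$ with $\nu(p)=1$ shows that its function $\varphi$ is also defined over the subring. So we may specialise it.

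It remains to show that $\varphi$ is positive. Choose a lattice point $m$ in the relative interior of the facet, and a lattice point $e$ with $\nu(e)=1$. Put $g=rm+e$. Modulo $\ft^{k+1}$, the exponents of $\vartheta_{g,C'}$ differ from $g$ by vectors in a finite set which is independent of $g$. So for large $r$, those with $\nu=1$ lie in $C'$. By (b), the part of $\vartheta_{g,C'}$ with $\nu=1$ is $x^g$. Hence $x^g\varphi$ is the corresponding part of $\vartheta_{g,C}$, which is positive by Definition \ref{theta}.
\end{proof}

\section{Positivity for LP algebras with generic constant terms}

Fix a generic point $Q_0$ with positive coordinates, and write $\vartheta_g=\vartheta_{g,Q_0}$. Denote a Laurent monomial in $\mathbf x,\mathbf t,\mathbf y$ by $\xi^\mu$. Let $\bar\mu\in\Z^n$ be its $\mathbf x$-exponent and $|\mu|$ its total $\mathbf t$-degree. Put
$$\vartheta_{\mu,Q}=\xi^\mu x^{-\bar\mu}\,\vartheta_{\bar\mu,Q},\qquad\vartheta_\mu=\vartheta_{\mu,Q_0}.$$
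Thus the $\vartheta_\mu$ are the $\vartheta_g$ multiplied by Laurent monomials in the frozen variables.

\subsection{The theta basis}

Since $\vartheta_{m,Q}\equiv x^m\pmod\ft$, every element of $\Z[\mathbf y][\mathbf x^{\pm1}][[\mathbf t]]$ has a unique convergent expansion $\sum_m\alpha_m\vartheta_{m,Q}$ with $\alpha_m\in\Z[\mathbf y][[\mathbf t]]$.

\begin{lem}\label{structure}
For a product of theta functions, every $\alpha_m$ has non-negative coefficients.
\end{lem}

\begin{proof}
Work modulo $\ft^{k+1}$. The maps in Theorem \ref{walls}(c) are ring automorphisms, so $\alpha_m$ is the same in all chambers. Compute it in a chamber whose closure contains $m$. By Theorem \ref{walls}(b), it is the coefficient of $x^m$ in the product, which is positive.
\end{proof}

\begin{lem}\label{polynomial}
Let $x_i'$ be obtained by mutating the initial seed at $i$. Then $x_i'=F_i/x_i$ and $\A=\Z[\mathbf y,x_1,\ldots,x_n,x_1',\ldots,x_n']$.
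\end{lem}

\begin{proof}
For $i\ne j$, the polynomial $F_j|_{x_i=0}$ is non-zero and does not involve $A_i$. So $F_i$ does not divide it, and $\hat F_j=F_j$.

We have $A_i=x_ix_i'-G_i$. Hence $\mathbf y,\mathbf x,\mathbf x'$ generate the ambient field, and are algebraically independent. By Theorem \ref{laurent} for the initial cluster, every cluster variable lies in $\Z[\mathbf y,\mathbf x^{\pm1},\mathbf x']$. By the same theorem for the $i$th adjacent cluster, $x_i$ does not occur in its denominator.
\end{proof}

\begin{prop}\label{basis}
The $\vartheta_\mu$ are Laurent polynomials. They form a $\Z$-basis of $\A^\pm$ with non-negative structure constants.
\end{prop}

\begin{proof}
For $g\in\Z^n$, let $J=\{i:g(i)<0\}$ and put
$$L_g=x^g\prod_{i\in J}f_i^{-g(i)}=\prod_{i\notin J}x_i^{g(i)}\prod_{i\in J}(t_ix_i')^{-g(i)}.$$
The relations $x_ix_i'=F_i$ lower the degree in $\mathbf x'$. So by Lemma \ref{polynomial} the $L_g$ span $\A^\pm$ over $\Z[\mathbf y^{\pm1},\mathbf t^{\pm1}]$.

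Consider a $g$-configuration at $Q_0$. If $i\notin J$ and $v(z)>0$, then $v(X_i(z))\ge0>v(c_i)$. So all colours lie in $J$. Suppose in addition that every $a_z$ vanishes on $J$. Then $X_i=w^{g(i)}$ for $i\in J$, and the points of colour $i$ may be any subset of the $-g(i)$ roots of $w^{g(i)}=c_i$. These configurations contribute
$$x^g\prod_{i\in J}\big(f_i|_{x_j=0\ (j\in J)}\big)^{-g(i)}$$
to $\vartheta_g$. If $g$ is plus or minus a unit vector there are no other configurations, so $x_i$ and $t_ix_i'$ are theta functions. In general, $L_g-\vartheta_g$ involves only exponents $g+a$ with $a\in\N^n$ and $a|_J\ne0$.

By Lemma \ref{structure},
$$L_g=\vartheta_g+\sum_\mu n_\mu\vartheta_\mu\qquad\text{with }n_\mu\in\N.$$
There is no cancellation on the right, and the left is a Laurent polynomial. So the sum is finite, and $\vartheta_g$ is a Laurent polynomial. If $n_\mu\ne0$, then $\xi^\mu$ occurs in $L_g-\vartheta_g$. Hence $\sum_i\max(-\bar\mu(i),0)<\sum_i\max(-g(i),0)$, and induction on this quantity gives $\vartheta_g\in\A^\pm$.

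So the $\vartheta_\mu$ span $\A^\pm$. They are independent by the uniqueness of expansions, and Lemma \ref{structure} gives the last claim.
\end{proof}

\subsection{Leading terms}

The following is the analogue, for our theta functions, of valuative independence \cite{CMMM}.

\begin{prop}\label{leading}
Let $\ell$ be an injective real linear form on the lattice of exponents $\mu$. If $\mu\ne\mu'$, then the $\ell$-least exponents of $\vartheta_\mu$ and $\vartheta_{\mu'}$ are different.
\end{prop}

\begin{proof}
We write $\nu(\kappa)$ for $\nu(\bar\kappa)$. Let $C,C',\nu,\varphi$ be as in Theorem \ref{walls}(c). Let $r\ge1$, and let $\kappa$ be an exponent with $\nu(\kappa)=e>0$ and $|\kappa|\le r|\mu|+k$. As all coefficients are non-negative, we have the following rule.
\begin{itemize}
\item[$(*)$] $\kappa$ occurs in $\vartheta_{\mu,C}^r$ if and only if it is an exponent of $\vartheta_{\mu,C'}^r$ plus a sum of $e$ exponents of $\varphi$.
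\end{itemize}
Note that $0$ is an exponent of $\varphi$.

Suppose that $\kappa_0$ is the least exponent of both functions. Put $k=2|\kappa_0|-|\mu|-|\mu'|$.

\textbf{Step 1}: tracing $\kappa_0$ back. Start at $Q_0$, in a chamber $C_0$ of $\HH_k$, and travel in the direction $\bar\kappa_0$. Suppose we reach a facet, with data $\nu_1,\varphi_1$, and enter a chamber $C_1$. Use $(*)$ to choose an exponent $\kappa_1$ of $\vartheta_{\mu,C_1}$ which gives rise to $\kappa_0$. Continue in the direction $\bar\kappa_1$, and repeat.

Since $\nu_j(\kappa_j)=\nu_j(\kappa_{j-1})>0$, Lemma \ref{lines} shows that the path never meets two hyperplanes at once. Each change of exponent lowers the $\mathbf t$-degree, which is bounded below by $|\mu|$. So the path ends in a ray inside one chamber. The direction of this ray lies in the closure of the chamber. By Theorem \ref{walls}(b), the last exponent is $\mu$.

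Do the same for $\mu'$. As $\mu\ne\mu'$, the two sequences agree up to some $\kappa_h$ and then continue with $\kappa_{h+1}\ne\kappa_{h+1}'$. Put $\delta_h=\kappa_{h+1}-\kappa'_{h+1}$. Then
$$\kappa_h+\delta_h=\kappa_{h+1}+(\kappa_h-\kappa_{h+1}').$$
By $(*)$ and the choice of $k$, this exponent occurs in $\vartheta_{\mu,C_h}$. Similarly, $\kappa_h-\delta_h$ occurs in $\vartheta_{\mu',C_h}$.

\textbf{Step 2}: carrying $\delta_h$ to $Q_0$. For $1\le j\le h$, write $\kappa_{j-1}-\kappa_j$ as a sum of $\nu_j(\kappa_j)$ exponents of $\varphi_j$, and let $\beta_j$ be one of them. Define
$$\delta_{j-1}=\delta_j+\nu_j(\delta_j)\beta_j.$$
These maps are invertible because $\nu_j(\beta_j)=0$. So $\delta_0\ne0$.

Let $r$ be large, and put $\hat\kappa_j=r\kappa_j+\delta_j$. Then $\hat\kappa_h$ occurs in $\vartheta^r_{\mu,Q}$ for every generic $Q\in C_h$. Also
$$\hat\kappa_{j-1}-\hat\kappa_j=r(\kappa_{j-1}-\kappa_j)+\nu_j(\delta_j)\beta_j$$
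is a sum of $\nu_j(\hat\kappa_j)$ exponents of $\varphi_j$.

Travel from $Q_0$ in the directions given by $\hat\kappa_0,\ldots,\hat\kappa_h$, turning at the hyperplanes $\ker\nu_j$. As $r\to\infty$ this path converges to the first part of the path in Step 1. So for large $r$ it turns in the same facets and enters $C_h$.

Choose $k'\ge k$ larger than all $|\hat\kappa_j|-r|\mu|$. Apply $(*)$ for $\HH_{k'}$ along this path, from $C_h$ back to $Q_0$. Where the path is straight, use the exponent $0$. At the $j$th turn, the function $\varphi$ of order $k'$ reduces to $\varphi_j$ modulo $\ft^{k+1}$, since it is determined by the theta functions on the two sides. So it has all the exponents of $\varphi_j$. We conclude that $r\kappa_0+\delta_0$ occurs in $\vartheta_\mu^r$. In the same way, $r\kappa_0-\delta_0$ occurs in $\vartheta_{\mu'}^r$.

Both powers have least exponent $r\kappa_0$. Hence $\ell(\delta_0)=0$, which contradicts $\delta_0\ne0$.
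\end{proof}

\subsection{Cluster monomials are theta functions}

\begin{proof}[Proof of part (C) of the Main Theorem]
Let $u$ be a cluster monomial. By Proposition \ref{basis} it is a finite sum $u=\sum n_\mu\vartheta_\mu$ with $n_\mu\in\Z$. Fix $\mu$ with $n_\mu\ne0$.

By Proposition \ref{leading}, for every injective $\ell$ the summands have distinct least exponents. So the minimum of $\ell$ on $\mathrm{Newt}(u)$ is at most its minimum on $\mathrm{Newt}(\vartheta_\mu)$. It follows that $\mathrm{Newt}(\vartheta_\mu)\subseteq\mathrm{Newt}(u)$ in the initial cluster.

Both functions lie in $\U$. By Lemma \ref{newton}, the inclusion also holds in the cluster of $u$, where $\mathrm{Newt}(u)$ is a point. Thus $\vartheta_\mu=\lambda u$ with $\lambda\in\Z$. The coefficient of $\xi^\mu$ in $\vartheta_\mu$ is $1$, so $\lambda=\pm1$.

Choose the signs of the cluster variables so that they are theta functions. Then every cluster monomial is positive in the initial cluster, so it belongs to the basis $\{\vartheta_\mu\}$.

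Now fix any cluster and any basis element $\vartheta_\mu$. Choose a monomial $u$ in that cluster which clears the denominator of $\vartheta_\mu$. The expansion of $u\vartheta_\mu$ in this cluster is a combination of distinct cluster monomials, that is, of distinct basis elements. Its coefficients are therefore structure constants, and these are non-negative by Proposition \ref{basis}.

So every basis element, and in particular every cluster variable, is positive in every cluster. Finally, choose the signs of the exchange polynomials so that $\hat F_i=x_ix_i'$ in every seed. They are then positive as well.
\end{proof}

\end{document}
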